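\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{definition}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}

\title{Gaussian Fluctuations of Reaction--Diffusion Fronts\\ with Wright--Fisher Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the front of a one-dimensional reaction--diffusion equation with a Lipschitz reaction term and Wright--Fisher noise of fixed strength. The front is known to have a deterministic speed. Whenever one state invades the other at positive speed, we prove that the position of the front satisfies a functional central limit theorem with positive variance. We also prove that the profile seen from the front converges exponentially fast, in total variation, to a unique travelling wave. The results hold at every noise strength for every nonnegative reaction term other than zero, and in particular for the stochastic Fisher--KPP equation. The proof carries over to the continuum a renewal scheme that Alvarenga and Deshayes developed for contact processes in dynamic environments.
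\end{abstract}

\section{Introduction}

The \textbf{Fisher--KPP equation} $\partial_tu=\frac12\partial_x^2u+u(1-u)$ models the spread of an advantageous gene along a line, with $u_t(x)\in[0,1]$ the proportion of carriers at $x$. In a population of finite density, the random sampling of offspring adds a noise term \cite{Shi88,MT95}. Allowing a general reaction term, one arrives at
\begin{equation}\label{spde}
\partial_tu=\tfrac12\partial_x^2u+f(u)+\sigma\sqrt{u(1-u)}\,\dot W,\qquad x\in\R,
\end{equation}
where $\dot W$ is space-time white noise, $\sigma>0$ and $f(0)=f(1)=0$.

Two properties of \eqref{spde} are well established. First, a solution started from a step keeps a \textbf{compact interface}: it equals $1$ to the left of a point $L_t$ and $0$ to the right of a point $R_t$. Second, $R_t/t$ converges to a constant. For $f(u)=u(1-u)$ and small $\sigma$, both were proved by Mueller and Sowers \cite{MS95}, who also showed that the profile seen from the front has a limit law. Conlon and Doering \cite{CD05} studied the speed at other noise strengths, and Mueller, Mytnik and Quastel \cite{MMQ11} proved the Brunet--Derrida correction as $\sigma\to0$. For general $f$ and every $\sigma$, both properties are due to Mueller, Mytnik and Ryzhik \cite{MMR21}.

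Much less is known about fluctuations. The physics literature describes the front as diffusing around its mean position, and predicts how the diffusion constant depends on $f$ and $\sigma$ \cite{BDMM06,BHK18}. In the neutral case $f=0$, where the front has a martingale position and speed zero, Tribe \cite{Tri95} proved convergence to Brownian motion and Mueller and Tribe \cite{MT97} constructed the stationary interface. Recently Etheridge, Forien, Hughes and Penington \cite{EFHP26} obtained Brownian fluctuations for fully pushed fronts in the limit $\sigma\to0$. To our knowledge, no central limit theorem has been established for a moving front of \eqref{spde} at a fixed $\sigma>0$, even for $f(u)=u(1-u)$.

We prove such a theorem (Theorem~\ref{clt}), together with exponential convergence to a travelling wave (Theorem~\ref{wave}). The only assumption, besides Lipschitz continuity of $f$, is that $L_t$ has positive speed. It holds for all $\sigma>0$ when $f\ge0$ and $f\not\equiv0$ (Corollary~\ref{cor}), so pulled, semi-pushed and pushed fronts are all covered. Fronts of speed zero and interfaces that spread in both directions are not.

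For lattice systems, central limit theorems of this kind go back to Galves and Presutti \cite{GP87} and to the break points of Kuczek \cite{Kuc89}; see \cite{AV26} for recent results on interfaces. Our starting point is the version of this method due to Alvarenga and Deshayes \cite{AD25}, which does not need additivity. They ask for two things at the front, uniformly over all compatible configurations: that the population survives, and that the future of the front does not depend on the configuration. They locate such a moment by restarting at failure times with short tails, in the tradition of \cite{Dur84}.

The main obstacle to using this scheme for \eqref{spde} is that there is no rightmost particle. The mass near $R_t$ can be arbitrarily small and spread over an arbitrarily long stretch, so its chance of survival has no lower bound. We therefore test a property with two ways of succeeding: the mass beyond a given line either disappears or produces a growing interval on which $u\equiv1$. Applying this test to many lines shows that a wide interface shrinks. Once the interface is narrow, all profiles between two steps can be made to merge, which gives the required invariance and hence renewal times.

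Section~\ref{s:model} contains the model and the results. The special property and the renewal times are introduced in Section~\ref{s:special}, and the estimates on them are proved in Section~\ref{s:est}. Section~\ref{s:iid} establishes the i.i.d.\ structure, and Section~\ref{s:proofs} deduces the theorems. Section~\ref{s:constr} supplies the underlying constructions, and Section~\ref{s:open} lists some questions.

\section{Model and main results}\label{s:model}

\subsection{Notation for profiles}

A \textbf{profile} is a Borel function $u:\R\to[0,1]$, up to null sets. Let $\cS$ be the set of profiles that equal a constant, $0$ or $1$, near each of $\pm\infty$. Let $\cJ\subset\cS$ consist of those equal to $1$ near $-\infty$ and to $0$ near $+\infty$. Both are Borel subsets of $L^1_{\rm loc}$. For $u\in\cJ$ put
\[
L(u)=\sup\{x:u=1\text{ on }(-\infty,x)\},\qquad R(u)=\inf\{x:u=0\text{ on }(x,\infty)\}.
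\]
The \textbf{width} of $u$ is $\Delta(u)=R(u)-L(u)$, and its \textbf{position} is
\[
M(u)=\int_0^\infty u\,dx-\int_{-\infty}^0(1-u)\,dx\ \in[L(u),R(u)].
\]
We write $\bar u=u(\cdot+R(u))$ for the profile seen from the front, and $H_x=\one_{(-\infty,x]}$. The heat kernel is $p_t$, its semigroup is $S_t$, and $\langle u,\phi\rangle=\int u\phi\,dx$.

\subsection{Dynamics and results}

Throughout, $\sigma>0$ is fixed and $f:[0,1]\to\R$ is Lipschitz with $f(0)=f(1)=0$. With $\kappa=2\,\mathrm{Lip}(f)$ we have $|f(u)|\le\kappa u(1-u)$. Constants $c,C\in(0,\infty)$ may change from line to line. Unless indicated, they depend only on $f$ and $\sigma$.

A \textbf{solution} of \eqref{spde} is an adapted $[0,1]$-valued process, continuous on $(0,\infty)\times\R$, such that for each $\phi\in C_c^\infty(\R)$,
\[
\langle u_t,\phi\rangle-\langle u_0,\phi\rangle-\int_0^t\big(\tfrac12\langle u_s,\phi''\rangle+\langle f(u_s),\phi\rangle\big)ds
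\]
is a continuous martingale with bracket $\sigma^2\int_0^t\langle u_s(1-u_s),\phi^2\rangle ds$. We write $\PP_u$ for its law from $u$, $(\cF_t)$ for the filtration, and $L_t=L(u_t)$, and similarly $R_t,\Delta_t,M_t$. The path $t\mapsto M_t$ is continuous.

\begin{rk}[Theorems 1.1 and 1.2 of \cite{MMR21}]\label{mmr}
For $u_0\in\cJ$ a solution exists, is unique in law and stays in $\cJ$. Almost surely $R_t/t$ converges to a finite constant $V_+(f,\sigma)$. Moreover,
\[
\lim_{\sigma\to\infty}\sigma^2V_+(f,\sigma)=c_f:=\int\mu(dw)\int_\R f(w(x))\,dx .
\]
Here $\mu$ is the stationary law, modulo translations, of the equation with $f=0$ and $\sigma=1$. It is unique and is carried by continuous profiles in $\cJ$ \cite{MT97}.
\end{rk}

If $u$ solves \eqref{spde}, then $1-u_t(-x)$ solves it with $\tilde f(u)=-f(1-u)$. Hence $L_t/t$ converges almost surely to $V_-(f,\sigma):=-V_+(\tilde f,\sigma)$. Our assumption is that the state $1$ invades:
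\begin{equation}\label{H}
V_-(f,\sigma)>0. \tag{H}
\end{equation}
The case $V_+<0$ reduces to this one by the same symmetry.

\begin{thm}[CLT for the front]\label{clt}
Assume \eqref{H}. Then $V_-=V_+=:v$, and there is $\varsigma\in(0,\infty)$ such that, for every $u_0\in\cJ$,
\[
\Big(\frac{M_{nt}-vnt}{\varsigma\sqrt n}\Big)_{t\ge0}
\]
converges in distribution in $C[0,\infty)$ to a standard Brownian motion as $n\to\infty$. Also $\Delta_t=O(\log t)$ almost surely. In particular, both $(R_t-vt)/\sqrt t$ and $(L_t-vt)/\sqrt t$ converge in distribution to $\mathcal N(0,\varsigma^2)$.
\end{thm}

\begin{thm}[Convergence to the travelling wave]\label{wave}
Assume \eqref{H}. The process $(\bar u_t)$ has a unique invariant probability measure $\pi$ on $\{u\in\cJ:R(u)=0\}$. Under $\pi$ the width has a finite exponential moment, and for all $u\in\cJ$ and $t\ge0$,
\[
\|\PP_u(\bar u_t\in\cdot)-\pi\|_{\rm TV}\le Ce^{C\Delta(u)-ct}.
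\]
\end{thm}

\begin{cor}\label{cor}
The conclusions of Theorems~\ref{clt} and~\ref{wave} hold
\begin{enumerate}
\item for every $\sigma>0$, if $f\ge0$ and $f\not\equiv0$;
\item for all sufficiently large $\sigma$, if $c_f>0$.
\end{enumerate}
\end{cor}

\subsection{Duality, attractivity and local extinction}

We collect the tools that replace a graphical construction. The three lemmas are variants of standard facts. They are proved in Section~\ref{s:constr} and do not use \eqref{H}.

For the \textbf{neutral} equation $f=0$ we use Shiga's duality \cite{Shi88}. Start Brownian particles from a finite set $A\subset\R$, and let each pair merge at a rate equal to a suitable constant times its collision local time. If $(Y^j_t)_j$ are the particles present at time $t$, then
\begin{equation}\label{dual}
\E\prod_{x\in A}u_t(x)=\E\prod_ju_0(Y_t^j).
\end{equation}
The same holds with $1-u$ in place of $u$. This identity gives uniqueness in law for the neutral equation.

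A \textbf{generalised solution} is defined like a solution, with $f(z)$ replaced by $\beta z(1-z)$ for a predictable field $\beta$ with $|\beta|\le\kappa$.

\begin{lem}[Change of measure]\label{girs}
Let $z$ be a generalised solution under $\PP$ with $z_0\in\cS$, and let $T<\infty$. There is a probability $\QQ$, equivalent to $\PP$ on $\cF_T$, under which $z$ is a neutral solution on $[0,T]$. The relative entropy of $\QQ$ with respect to $\PP$ is at most $\frac{\kappa^2}{2\sigma^2}\E_\QQ\int_0^T\langle z_s,1-z_s\rangle ds$.
\end{lem}

\begin{lem}[Attractivity]\label{mono}
Let $u_0\le u_0'$ belong to $\cS$ and let $f\le f'$. Solutions with data $(u_0,f)$ and $(u_0',f')$ can be coupled so that $u_t\le u_t'$ for all $t$.
\end{lem}

\begin{lem}[Local extinction]\label{ext}
Let $j\in\R$ and consider either of the following cases:
\begin{enumerate}
\item[(i)] $\Lambda=[\frac14,1]\times[j-1,j+2]$ and $\Lambda'=[\frac12,1]\times[j,j+1]$;
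\item[(ii)] $\Lambda=(0,1]\times[j-1,j+2]$, $\Lambda'=(0,1]\times[j,j+1]$, and $u_0=0$ on $[j-1,j+2]$.
\end{enumerate}
Then every solution satisfies $\PP(u\not\equiv0\text{ on }\Lambda')\le C\sup_{(t,x)\in\Lambda}S_tu_0(x)$.
\end{lem}

In case (i) the supremum is at most $C\int e^{-|y-j|}u_0(y)dy$. Summing over $j$ gives, for $u_0\in\cJ$,
\begin{equation}\label{tail}
\PP(R_1>x)\le C\int\min\{1,e^{y-x}\}\,u_0(y)\,dy .
\end{equation}

As in \cite{MMR21}, Lemma~\ref{girs} gives uniqueness in law for all $u_0\in\cS$, because for a solution of \eqref{spde} the density is a functional of the path. By Lemma~\ref{ext}(ii), applied to $u$ and to $1-u$, solutions stay in $\cS$. They therefore form a Markov family on $\cS$.

Attractivity and subadditivity yield the speeds $V_\pm$, but they neither compare the two speeds nor control fluctuations. For that we need renewal times.

\section{Special property and renewal times}\label{s:special}

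Until the end of Section~\ref{s:iid} we assume \eqref{H}. The results stated in this section are proved in Section~\ref{s:est}.

\subsection{Special property}

We start with two linear bounds. An interval on which $u\equiv1$ is called an \textbf{island}.

\begin{lem}\label{lin}
There are $a,b>0$ such that, for every $u_0\in\cJ$, the random variable
\[
Z=\sup_{t\ge0}\max\{L_0+2at-L_t,\ R_t-R_0-bt\}
\]
satisfies $\PP(Z>z)\le Ce^{-cz}$ for all $z\ge0$. Note that $\Delta_t\le\Delta_0+bt+2Z$.
\end{lem}

\begin{lem}\label{isl}
Let $u_0\in\cS$ equal $1$ on $[y-\ell,y+\ell]$, and let $0\le z\le\ell$. With probability at least $1-Ce^{-cz}$, for all $t>0$ we have $u_t(x)=1$ whenever $|x-y|\le\ell-z+2at$.
\end{lem}

The next definition involves a speed $B\ge b+2a$ and an integer $r_0\ge2$, both to be chosen. Put $r_k=2^kr_0$.

\begin{definition}\label{special}
Fix $u_0\in\cJ$ and $x\in\R$. For $t>0$ let $\ell_t$ be the largest $\ell$ such that $u_t\equiv1$ on $[y-\ell,y+\ell]$ for some $y\ge x-1$, with $\ell_t=0$ if there is none. Let
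\[
D_t=\max\{x+Bt-R_t,\ \ell_t\}.
\]
The \textbf{special property} holds at an integer time $t\ge0$ if $D_{t+r_k}\ge ar_k$ for all $k\ge0$. The \textbf{failure time} $F(t)$ is the smallest $r_k$ for which this inequality fails, and is $\infty$ if there is none.
\end{definition}

Thus $D_t$ is large either because the front has fallen far behind the line $x+Bt$, or because a large island has formed to the right of $x-1$. The time $t+F(t)$ is a stopping time.

\begin{prop}\label{fail}
One can choose $B$ and $r_0$ so that, uniformly in $u_0$, $x$ and $t$,
\[
\PP(F(t)=\infty\mid\cF_t)\ge c,\qquad \PP(r<F(t)<\infty\mid\cF_t)\le Ce^{-cr}.
\]
\end{prop}

Restarting at failure times will show that the interface quickly becomes narrow.

\begin{prop}\label{ret}
There are $K_0,\theta,\theta'>0$ such that $\eta=\min\{n\in\mathbb N_0:\Delta_n\le K_0\}$ satisfies
\[
\E_ue^{\theta'\eta}\le e^{\theta\Delta(u)}\qquad\text{for all }u\in\cJ .
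\]
The constant $\theta$ can be taken so small that $\sup_u\E_ue^{4\theta Z}<\infty$.
\end{prop}

The last ingredient is the counterpart of the invariance property in \cite{AD25}: with positive probability, all profiles lying between two steps have the same future.

\begin{prop}\label{inv}
For every $K>0$ there are an integer $T\ge1$, a number $p\in(0,\frac12]$ and a probability measure $\nu$ on $\cJ$ such that
\[
\PP_u(u_T\in\cdot)\ge p\,\nu\qquad\text{whenever }H_{-K}\le u\le H_0 .
\]
\end{prop}

\subsection{Definition of the renewal times}\label{s:def}

By Lemma~\ref{lin} there is $K_1$ with $\PP_u(\Delta_1\le\Delta_0+K_1)\ge\frac12$ for all $u\in\cJ$. Fix $T,p,\nu$ given by Proposition~\ref{inv} for $K=K_0+K_1+1$.

We realise the process by Nummelin's splitting \cite{Num78}, with one extra coin. Run it until the first integer time $t$ with $\Delta_t\le K_0$. Independently of the past, toss a coin with heads probability $p$, and draw $\xi$ uniformly from $\{0,1\}$. Put $X=R_t+\xi$ and $w=u_t(\cdot+X)$. For either value of $\xi$ we have $H_{-K}\le w\le H_0$. Draw $u_{t+T}(\cdot+X)$ from
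\[
\nu\quad\text{on heads},\qquad\frac{\PP_w(u_T\in\cdot)-p\nu}{1-p}\quad\text{on tails}.
\]
Fill in the path on $(t,t+T)$ with its conditional law given the endpoints, and repeat the procedure from time $t+T$. The resulting process has law $\PP_{u_0}$.

On heads, we call $t+T$ a \textbf{renewal time} and $X$ its \textbf{renewal point}. We list them in order as $(\tau_i,X_i)_{i\ge1}$.

\section{Estimates for the special property}\label{s:est}

\subsection{Linear bounds}

\begin{proof}[Proof of Lemma~\ref{lin}]
Summing Lemma~\ref{ext}(ii) over unit intervals shows that $\sup_{t\le1}R_t$ has a Gaussian upper tail under $\PP_{H_0}$. Since $u_n\le H_{R_n}$, attractivity and the Markov property give a constant $C_0\ge1$ with
\[
\E\big[\exp\big(\sup\nolimits_{t\le1}R_{n+t}-R_n\big)\mid\cF_n\big]\le C_0 .
\]
Hence $\E\exp(\sup_{t\le1}R_{n+t}-R_0)\le C_0^{n+1}$. Markov's inequality, summed over $n$, gives the bound on $R$ with $b=1+\log C_0$.

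By symmetry, $L_t\ge L_0-b't-Z'$ for all $t$, where $b'$ is a constant and $Z'$ has an exponential tail. Fatou's lemma and \eqref{H} therefore give an integer $T_1$ with $\E_{H_0}L_{T_1}>0$. Consequently $\rho=\E_{H_0}e^{-\lambda L_{T_1}}<1$ for some small $\lambda>0$. Using $u_{nT_1}\ge H_{L_{nT_1}}$ as above, we get
\[
\E\exp\big(-\lambda(\inf\nolimits_{t\le T_1}L_{nT_1+t}-L_0)\big)\le C\rho^n .
\]
Choose $a>0$ with $\rho e^{2a\lambda T_1}<1$, apply Markov's inequality, and sum over $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{isl}]
By attractivity and translation we may take $y=0$ and $u_0=\one_{[-\ell,\ell]}$. Let $u^1,u^2$ be independent solutions started from $\one_{(-\infty,\ell]}$ and $\one_{[-\ell,\infty)}$. Put
\[
\zeta=\inf\{t>0:\ u^1_t\not\equiv1\text{ on }(-\infty,0]\ \text{ or }\ u^2_t\not\equiv1\text{ on }[0,\infty)\}.
\]
Up to time $\zeta$, at each point at least one of $u^1,u^2$ equals $1$. So $u=u^1+u^2-1$ satisfies
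\[
f(u)=f(u^1)+f(u^2),\qquad u(1-u)=u^1(1-u^1)+u^2(1-u^2).
\]
By independence, $u$ solves the martingale problem up to $\zeta$. Continuing it after $\zeta$ with fresh noise gives a solution from $u_0$, whose law is $\PP_{u_0}$ by uniqueness.

Apply Lemma~\ref{lin} to $u^1$ and to the mirror image of $u^2$. With probability at least $1-Ce^{-cz}$, for all $t$ we have $u^1_t\equiv1$ on $(-\infty,\ell-z+2at]$ and $u^2_t\equiv1$ on $[-\ell+z-2at,\infty)$. On this event $\zeta=\infty$, and the conclusion holds.
\end{proof}

\subsection{Proof of Proposition~\ref{fail}}

We first show that a fixed amount of mass creates an island with probability bounded below, however thinly it is spread.

\begin{lem}\label{ign}
Let $\delta>0$, $\ell>0$ and $r\ge2$. There is $q=q(\delta,\ell,r)>0$ such that, whenever $u_0\in\cJ$ and $\int_x^\infty u_0\ge\delta$,
\[
\PP\big(u_r\equiv1\text{ on }[y-\ell,y+\ell]\text{ for some }y\ge x-1\big)\ge q .
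\]
\end{lem}

\begin{proof}
Constants in this proof may depend on $\delta,\ell,r$. By translation and attractivity, assume that $x=0$ and that $u_0$ has compact support in $[0,\infty)$ and mass exactly $\delta$. The relative entropy in Lemma~\ref{girs} is then at most $\kappa^2r\delta/(2\sigma^2)$, since the neutral equation conserves expected mass. For any event $E\in\cF_r$, the entropy inequality gives
\[
\QQ(E)\log\frac1{\PP(E)}\le\log2+\frac{\kappa^2r\delta}{2\sigma^2}.
\]
So it suffices to treat the neutral equation.

Let $I=[-\ell,\ell]$ and start the dual particles from a finite set $A\subset I$. Let $N(J)$ be the number of particles in a bounded interval $J$ at time $1$. Apply \eqref{dual} to $1-w$, where $w$ is a neutral solution from $\varepsilon\one_J$. By Lemma~\ref{ext}(i),
\[
1-\E(1-\varepsilon)^{N(J)}\le\PP(w_1\not\equiv0\text{ on }I)\le C\varepsilon\int_Je^{-|y|}dy .
\]
Letting $\varepsilon\to0$ gives $\E N(J)\le C\int_Je^{-|y|}dy$, uniformly in $A$. Hence there is $n_0$, independent of $A$, such that with probability at least $\frac12$ there are at most $n_0$ particles at time $1$, all in $[-n_0,n_0]$.

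Divide $[1,\frac32]$ into $n_0$ equal slots. Suppose a slot starts with between $2$ and $n_0$ particles in a given bounded interval. Then some pair merges during the slot with probability at least some $c>0$. Also, all particles stay in a larger bounded interval with probability at least $1-c/2$. Iterating, with probability bounded below there is a single particle at time $\frac32$, lying in a fixed bounded interval. Its position at time $r$ has a density bounded below on $[-1,1]$. Therefore \eqref{dual} gives
\[
\E\prod_{x'\in A}u_r(y+x')\ge c\int_{y-1}^{y+1}u_0\qquad(y\in\R).
\]
Let $A$ increase to a dense subset of $I$. By continuity of $u_r$, the left side converges to $\PP(u_r\equiv1\text{ on }y+I)$.

Let $\Xi$ be the Lebesgue measure of $\{y\ge-1:u_r\equiv1\text{ on }y+I\}$. Integrating over $y$ gives $\E\Xi\ge2c\delta$. On the other hand $\Xi\le\int u_r$, and $\E(\int u_r)^2\le\delta^2+\sigma^2r\delta$. The Cauchy--Schwarz inequality now bounds $\PP(\Xi>0)$ from below.
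\end{proof}

\begin{proof}[Proof of Proposition~\ref{fail}]
Suppose $D_{t+r_k}\ge ar_k$. Apply Lemma~\ref{lin} or Lemma~\ref{isl} at time $t+r_k$ with $z=ar_k$, according to which term attains the maximum in $D_{t+r_k}$. Since $B\ge b+2a$, in both cases
\begin{equation}\label{next}
\PP\big(D_{t+r_{k+1}}<ar_{k+1}\mid\cF_{t+r_k}\big)\le Ce^{-cr_k}.
\end{equation}
The constants do not depend on $B$ or $r_0$. Fix $r_0$ so large that the right sides of \eqref{next} sum over $k\ge0$ to at most $\frac12$. The second assertion follows from \eqref{next}. For the first, it remains to bound $\PP(D_{t+r_0}\ge ar_0\mid\cF_t)$ from below.

Put $x_t=x+Bt$. Suppose first that $\int_{x_t}^\infty u_t<\delta$. By \eqref{tail},
\[
\PP(R_{t+1}>x_t+h\mid\cF_t)\le C(\delta+e^{-h}).
\]
Fix $\delta$ small and $h$ large so that this is at most $\frac14$, and so that $\PP(Z>h)\le\frac14$ in Lemma~\ref{lin}. With conditional probability at least $\frac12$ we then have $R_{t+r_0}\le x_t+2h+br_0$. Taking $B=b+2a+2h$ gives $D_{t+r_0}\ge ar_0$ on this event.

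If instead $\int_{x_t}^\infty u_t\ge\delta$, then Lemma~\ref{ign} gives $\ell_{t+r_0}\ge ar_0$ with conditional probability at least $q(\delta,ar_0,r_0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{ret}}

\begin{lem}\label{alt}
Let $u_0\in\cJ$, $x\in\R$ and $s\in\mathbb N$. With probability at least $1-Ce^{-cs}$, either $R_s\le x+Bs$, or there is $y\ge x-1$ such that
\begin{equation}\label{cone}
u_t\equiv1\text{ on }[y-2a(t-s),\,y+2a(t-s)]\qquad\text{for all }t\ge s .
\end{equation}
\end{lem}

\begin{proof}
We may assume $s\ge2r_0$. Put $t_0=0$ and $t_{i+1}=t_i+F(t_i)$, and let $t_*$ be the last finite term. By Proposition~\ref{fail}, there is $\varepsilon>0$ with
\[
\E\big[e^{\varepsilon F(t)}\one_{F(t)<\infty}\mid\cF_t\big]\le1-c .
\]
Summing over the number of failures gives $\E e^{\varepsilon t_*}\le C$.

The special property holds at $t_*$, and some $r_k$ lies in $[s/4,s/2]$. So on $\{t_*\le s/2\}$, the stopping time $\zeta=\min\{n\in\mathbb N:D_n\ge as/4\}$ is at most $s$. We use the Markov property at $\zeta$, with $z=as/4$. If $x+B\zeta-R_\zeta\ge as/4$, Lemma~\ref{lin} gives $R_s\le x+Bs$. Otherwise $\ell_\zeta\ge as/4$, and Lemma~\ref{isl} gives \eqref{cone}. In each case the exceptional probability is at most $Ce^{-cs}$.
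\end{proof}

Fix an integer $m$ with $2am\ge B+2$. Applying Lemma~\ref{alt} to all relevant $x$ at once shows that the region just behind $R_s$ is soon filled.

\begin{lem}\label{fill}
Let $u_0\in\cJ$ and $s\in\mathbb N$. With probability at least $1-C(\Delta_0+s)e^{-cs}$,
\[
u_t\equiv1\text{ on }[R_s-(b+1)s,\,R_s]\qquad\text{for all }t\ge(m+1)s .
\]
\end{lem}

\begin{proof}
Outside an event of the stated probability, $Z\le s$ and the alternative in Lemma~\ref{alt} holds for every integer $x\in[L_0-(B+2)s,R_0+s]$. Since $Z\le s$, the integer $x$ with $R_s-Bs-1\le x<R_s-Bs$ lies in this range. For this $x$ the first option fails, so \eqref{cone} holds for some $y\ge R_s-(B+2)s$. As $u_s(y)=1$, we also have $y\le R_s$. Finally, for $t\ge(m+1)s$ we have $2a(t-s)\ge(B+2)s\ge(b+1)s$. Hence the interval in \eqref{cone} contains $[R_s-(b+1)s,R_s]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ret}]
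Put $B_1=m(b+1)$, and fix an integer $n>m$ with $2an-1\ge2B_1$. Given $u_0$ with $\Delta_0\ge1$, let $s=\lceil\Delta_0/(2B_1)\rceil$. Then $\Delta_0\le(2an-1)s$ and $ns\le C_1\Delta_0$ for a constant $C_1$. Consider the events
\begin{enumerate}
\item[(a)] $Z\le s$;
\item[(b)] $R_{ks}\le R_{(k-1)s}+(b+1)s$ for $1\le k\le n$;
\item[(c)] $u_{ns}\equiv1$ on $[R_{ks}-(b+1)s,R_{ks}]$ for $1\le k\le n-m$.
\end{enumerate}
On (a), all widths up to time $ns$ are at most $Cs$. Applying Lemmas~\ref{lin} and~\ref{fill} at the times $(k-1)s$ shows that the three events hold together with probability at least $1-Ce^{-cs}$.

Suppose they hold. By (a), $L_{ns}\ge L_0+(2an-1)s\ge R_0$. By (b), (c) and induction on $k$, we get $u_{ns}\equiv1$ on $(-\infty,R_{ks}]$ for all $k\le n-m$. By (b) again, $R_{ns}\le R_{(n-m)s}+B_1s$. Thus $\Delta_{ns}\le B_1s$, and we have proved
\begin{equation}\label{half}
\PP\big(\Delta_{ns}>\tfrac12\Delta_0+B_1\big)\le Ce^{-c\Delta_0}.
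\end{equation}

For small $\theta$, Lemma~\ref{lin} gives $\E e^{4\theta Z}\le C$, and hence $\E e^{2\theta\Delta_{ns}}\le Ce^{2\theta(1+bC_1)\Delta_0}$. By \eqref{half} and the Cauchy--Schwarz inequality,
\[
\E e^{\theta\Delta_{ns}}\le e^{\theta(\Delta_0/2+B_1)}+Ce^{-c\Delta_0/2+\theta(1+bC_1)\Delta_0}\le Ce^{\theta\Delta_0/2},
\]
once $\theta$ is small enough. Put $\theta'=\theta/(4C_1)$. There is then $K_0\ge1$ such that
\[
\E e^{\theta'ns+\theta\Delta_{ns}}\le Ce^{3\theta\Delta_0/4}\le e^{\theta\Delta_0}\qquad\text{whenever }\Delta_0>K_0 .
\]
Repeat this step, recomputing $s$ from the current width, until a step ends with width at most $K_0$. Along the resulting integer stopping times, $e^{\theta't+\theta\Delta_t}$ is a supermartingale. Each step lasts at least one unit of time, so Fatou's lemma gives $\E e^{\theta'\eta}\le e^{\theta\Delta_0}$.
\end{proof}

\subsection{Proof of Proposition~\ref{inv}}

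The idea of coupling two solutions so that their difference dies out is taken from \cite{Mue93,MS95}. We need it simultaneously for all intermediate profiles. The following lemma is proved in Section~\ref{s:constr}.

\begin{lem}\label{sand}
For each $K>0$ there is a law $\Pi$ of a pair of solutions $u^-\le u^+$, started from $H_{-K}$ and $H_0$, with the following properties.
\begin{enumerate}
\item The difference $z=u^+-u^-$ is a generalised solution.
\item If $H_{-K}\le u_0\le H_0$, there is a coupling in which $(u^-,u^+)$ has law $\Pi$, $u$ has law $\PP_{u_0}$, and $u^-\le u\le u^+$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{inv}]
Let $w$ solve \eqref{spde} from $1-\one_{(-K,0]}$. This profile dominates both $H_{-K}$ and $\one_{(0,\infty)}$. By attractivity, Lemma~\ref{lin} and its mirror image,
\[
\PP(w_t\not\equiv1\text{ on }(-\infty,0])\to0,\qquad\PP(w_t\not\equiv1\text{ on }[0,\infty))\to0 .
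\]
So $\PP(w_T\equiv1)>0$ for some integer $T$. By Lemma~\ref{girs}, the same is true for the neutral equation. Equivalently, the neutral solution from $\one_{(-K,0]}$ vanishes at time $T$ with positive probability. Applying Lemma~\ref{girs} to $z=u^+-u^-$ gives $\Pi(u^-_T=u^+_T)>0$.

On this event, $u_T=u^+_T$ in the coupling of Lemma~\ref{sand}. We may thus take $\nu=\Pi(u_T^+\in\cdot\mid u^-_T=u^+_T)$ and $p=\min\{\frac12,\Pi(u^-_T=u^+_T)\}$.
\end{proof}

\section{Renewal property and i.i.d.\ structure}\label{s:iid}

For $i\ge1$, let
\[
O_i=\sup_{\tau_i\le t\le\tau_{i+1}}\big(|L_t-X_i|+|R_t-X_i|\big).
\]

\begin{prop}\label{iid}
For every $u_0\in\cJ$, all the $\tau_i$ are finite almost surely. Moreover:
\begin{enumerate}
\item The pairs $(\tau_{i+1}-\tau_i,X_{i+1}-X_i)$, $i\ge1$, are i.i.d., with a law not depending on $u_0$.
\item The variables $\tau_{i+1}-\tau_i$, $|X_{i+1}-X_i|$ and $O_i$ have exponential tails, uniformly in $i\ge1$.
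\item For every $\lambda\in\R$, $\ \mathrm{Var}\big(X_2-X_1-\lambda(\tau_2-\tau_1)\big)\ge\frac14$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{ret}, the coins are tossed infinitely often, so every $\tau_i$ is finite.

(1) The pairs $(\tau_j,X_j)_{j\le i}$ are determined by the history up to time $\tau_i-T$, including the coins tossed at that time. The profile $u_{\tau_i}(\cdot+X_i)$ is drawn from $\nu$ independently of this history. From $\tau_i$ on, the construction is a translate of the same construction started from that profile. This proves (1).

(2) We have $\nu\le p^{-1}\PP_{H_0}(u_T\in\cdot)$. By Lemma~\ref{lin}, $|L|$ and $|R|$ therefore have exponential tails under $\nu$, and $\int e^{\theta\Delta}d\nu<\infty$. The law used on tails is at most $2\PP_w(u_T\in\cdot)$ with $\Delta(w)\le K_0$, so $e^{\theta\Delta}$ has bounded mean under it too.

By Proposition~\ref{ret}, the waiting time $\eta'$ from the end of one attempt to the next toss satisfies $\E e^{\theta'\eta'}\le C$. This holds conditionally on the history up to and including the previous toss. Jensen's inequality gives $\E e^{\varepsilon\theta'(\eta'+T)}\le(Ce^{\theta'T})^\varepsilon$ for $\varepsilon\in(0,1)$. Choose $\varepsilon$ with $(1-p)(Ce^{\theta'T})^\varepsilon<1$, and sum over the number of tails. This gives an exponential moment for $\tau_{i+1}-\tau_i$.

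After time $\tau_i$, the process translated by $X_i$ is a solution with initial law $\nu$. Let $Z$ be the variable of Lemma~\ref{lin} for this solution. Then
\[
O_i\le2\big(|L_{\tau_i}-X_i|+|R_{\tau_i}-X_i|+b(\tau_{i+1}-\tau_i)+Z\big),
\]
and $|X_{i+1}-X_i|\le O_i+1$. This proves (2).

(3) We have $X_2-X_1=(R_{\tau_2-T}-X_1)+\xi$, where $\xi$ is the variable drawn at time $\tau_2-T$. It is uniform on $\{0,1\}$ and independent of $(R_{\tau_2-T}-X_1,\ \tau_2-\tau_1)$. So it contributes $\frac14$ to the variance.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{clt}]
Define
\[
v=\frac{\E(X_2-X_1)}{\E(\tau_2-\tau_1)},\qquad
\varsigma^2=\frac{\mathrm{Var}\big(X_2-X_1-v(\tau_2-\tau_1)\big)}{\E(\tau_2-\tau_1)} .
\]
By Proposition~\ref{iid}, $0<\varsigma<\infty$, and $X_i-v\tau_i$ is a random walk with centred steps. For $t\ge\tau_1$ let $N(t)=\max\{i:\tau_i\le t\}$. Then $N(t)\le t$, and $N(t)/t\to1/\E(\tau_2-\tau_1)$ almost surely. By the Borel--Cantelli lemma, $O_i+\tau_{i+1}-\tau_i=O(\log i)$ almost surely. Since $L_t\le M_t\le R_t$, it follows that almost surely
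\[
\Delta_t=O(\log t),\qquad M_t-vt=X_{N(t)}-v\tau_{N(t)}+O(\log t).
\]
The strong law of large numbers gives $V_-=V_+=v$. Donsker's theorem and the random change of time \cite[Section 14]{Bil99} give the functional limit. The statements about $L_t$ and $R_t$ follow from the bound on $\Delta_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wave}]
By translation invariance, $(\bar u_t)$ is a Markov process. Let $P$ be its kernel at time $1$, let $G=\{\Delta\le K_0\}$, and let $\bar\nu$ be the image of $\nu$ under $u\mapsto\bar u$. By Proposition~\ref{inv} and the choice of $K_1$,
\[
P^T(u,\cdot)\ge p\,\bar\nu,\qquad P^{T+1}(u,\cdot)\ge\tfrac p2\,\bar\nu\qquad(u\in G).
\]
The set $G$ is reached almost surely from every state. So the chain is irreducible and aperiodic, and $G$ is a small set.

The function $U(u)=\E_ue^{\theta'\eta}$ satisfies $1\le U\le e^{\theta\Delta}$, and $PU=e^{-\theta'}U$ off $G$. By Lemma~\ref{lin}, $PU$ is bounded on $G$. Under these conditions, the geometric ergodic theorem \cite[Theorem 15.0.1]{MT09} gives a unique $P$-invariant probability $\pi$, with
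\[
\|P^n(u,\cdot)-\pi\|_{\rm TV}\le CU(u)e^{-cn}.
\]
For any $t$, the law at time $t$ from $\pi$ is also $P$-invariant, so it equals $\pi$. The distance to $\pi$ is then nonincreasing in $t$, which extends the bound to real times.

Finally, let $\eta^+$ be the first positive integer time in $G$. By \cite[Theorem 10.4.9]{MT09},
\[
\int e^{\varepsilon\Delta}d\pi=\int_G\pi(du)\,\E_u\sum_{n<\eta^+}e^{\varepsilon\Delta_n}.
\]
Here $\Delta_n\le K_0+b\eta^++2Z$, and both $\eta^+$ and $Z$ have exponential tails uniformly over $u\in G$. So the integral is finite for small $\varepsilon>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By uniqueness, $\mu$ is invariant modulo translations under $w\mapsto1-w(-\cdot)$. Hence $c_{\tilde f}=-c_f$, and Remark~\ref{mmr} applied to $\tilde f$ gives $\sigma^2V_-(f,\sigma)\to c_f$. This proves (2).

Now let $f\ge0$ and $f\not\equiv0$. A continuous profile in $\cJ$ takes every value in $[0,1]$, so $c_f>0$. If $u$ solves \eqref{spde} with parameters $(\varepsilon f,\sigma)$, then $u_{t/\varepsilon}(x/\sqrt\varepsilon)$ solves it with parameters $(f,\sigma\varepsilon^{-1/4})$. For $\varepsilon\le1$ we have $f\ge\varepsilon f$, so Lemma~\ref{mono} gives
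\[
V_-(f,\sigma)\ge V_-(\varepsilon f,\sigma)=\sqrt\varepsilon\,V_-(f,\sigma\varepsilon^{-1/4}).
\]
By the first paragraph, the right side is positive for small $\varepsilon$. Thus \eqref{H} holds.
\end{proof}

\section{Detailed constructions}\label{s:constr}

\subsection{Change of measure and local extinction}

On a possibly enlarged space, a generalised solution $z$ is driven by a white noise $W$. Its drift is at most $\kappa z$, so the mild form of the equation gives
\begin{equation}\label{mild}
z_t\le e^{\kappa t}S_tz_0+N_t,\qquad \E z_t\le e^{\kappa t}S_tz_0,
\end{equation}
where
\[
N_t(x)=\sigma\int_0^t\!\!\int e^{\kappa(t-s)}p_{t-s}(x-y)\sqrt{z_s(y)(1-z_s(y))}\,W(ds\,dy).
\]
The same applies to $1-z$.

\begin{proof}[Proof of Lemma~\ref{girs}]
Let $g=\sigma^{-1}\beta\sqrt{z(1-z)}$ and $A_t=\int_0^t\int g^2$. By \eqref{mild},
\[
\E A_T\le\frac{\kappa^2}{\sigma^2}e^{\kappa T}\int_0^T\!\!\int\min\{S_tz_0,\,S_t(1-z_0)\}\,dx\,dt=:C_2,
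\]
which is finite because $z_0\in\cS$. So $\mathcal E_t=\exp(-\int_0^t\int g\,dW-\frac12A_t)$ is a positive local martingale on $[0,T]$.

Stop $\mathcal E$ when $A$ reaches $n$, and let $\QQ_n$ be the corresponding probability. By Girsanov's theorem, $z$ is again a generalised solution under $\QQ_n$. The same estimate therefore gives $\QQ_n(A_T\ge n)\le C_2/n$. It follows that $\E\mathcal E_T=1$. Under $d\QQ=\mathcal E_T\,d\PP$ the drift vanishes, and the relative entropy equals $\frac12\E_\QQ A_T$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ext}]
We use the Laplace functional method for superprocesses, as in \cite{Isc88,Tri95}. Let $q=\sup_\Lambda S_tu_0(x)$. We may assume $e^\kappa q\le\frac14$.

\emph{Step 1: $u$ is small on $\Lambda$.} For $\omega=(t,x)$ and $\omega'=(t',x')$ in $\Lambda$, let $\Gamma$ be the difference of the kernels defining $N(\omega)$ and $N(\omega')$. The usual heat kernel estimates give $\iint\Gamma^2\le C|\omega-\omega'|^{1/2}$. Also,
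\[
\int_0^t\!\!\int p_{t-s}(x-y)^2S_su_0(y)\,dy\,ds=\int_0^t\frac{S_{(t+s)/2}u_0(x)}{\sqrt{4\pi(t-s)}}\,ds\le CS_tu_0(x)\le Cq,
\]
because $p_r\le\sqrt2\,p_t$ for $r\in[t/2,t]$. The Burkholder and Jensen inequalities, with $u^6\le u$, now give
\[
\E|N(\omega)-N(\omega')|^{12}\le C\Big(\iint\Gamma^2\Big)^5\iint\Gamma^2\,\E u\le Cq\,|\omega-\omega'|^{5/2}.
\]
Similarly $\E|N(\omega)|^{12}\le Cq$. By Kolmogorov's criterion, $\PP(\sup_\Lambda|N|\ge\frac14)\le Cq$.

Let $\zeta$ be the first time at which $|N|\ge\frac14$ somewhere in $\Lambda$, capped at $1$. By \eqref{mild}, $u\le\frac12$ on $\Lambda$ up to time $\zeta$.

\emph{Step 2: small solutions vanish.} On $[0,1]\times\R$, choose a smooth $h\ge0$ that vanishes exactly on $\overline{\Lambda'}$. Choose also a smooth $\chi$ with values in $[0,1]$, supported in $\overline\Lambda$ and equal to $1$ near $\overline{\Lambda'}$. For $\varepsilon\in(0,1]$ put $\phi=\alpha\chi(h+\varepsilon)^{-2}$.

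Near $\overline{\Lambda'}$, the function $\phi$ and its derivatives of order at most two are bounded by $C\alpha(h+\varepsilon)^{-4}$, while $\phi^2=\alpha^2(h+\varepsilon)^{-4}$. Elsewhere they are bounded uniformly in $\varepsilon$. So for a large constant $\alpha$, and all $\varepsilon$,
\[
\partial_t\phi+\tfrac12\partial_x^2\phi+\kappa\phi\le\tfrac{\sigma^2}8\phi^2+C\one_{\overline\Lambda}.
\]
Let $Y_t=\langle u_t,\phi_t\rangle+\frac{\sigma^2}8\int_0^t\langle u_s,\phi_s^2\rangle ds$. In both cases of the lemma, $Y_0=0$. By It\^o's formula, the drift of $e^{-Y_t}$ is at least
\[
e^{-Y_t}\Big(\tfrac{\sigma^2}2\langle u_t(1-u_t),\phi_t^2\rangle-\tfrac{\sigma^2}4\langle u_t,\phi_t^2\rangle-C\langle u_t,\one_{\overline\Lambda}(t,\cdot)\rangle\Big).
\]
Before $\zeta$, the first two terms have a nonnegative sum. Hence
\[
\E(1-e^{-Y_\zeta})\le C\iint_\Lambda\E u\le Cq .
\]
If $\zeta=1$ and $u\not\equiv0$ on $\Lambda'$, then $\iint_{\Lambda'}u>0$ by continuity, so $Y_\zeta\to\infty$ as $\varepsilon\to0$. By Fatou's lemma this event has probability at most $Cq$. Step 1 bounds $\PP(\zeta<1)$, which completes the proof.
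\end{proof}

\subsection{Construction of the couplings}

We approximate a coupling in which the difference of two ordered solutions is itself a Wright--Fisher population, as in the tracer dynamics of \cite{DF16}. Let $g_k(u)=\sqrt2\,\sigma\sin(k\pi u)/(k\pi)$. The sine expansion of the Brownian bridge covariance gives
\begin{equation}\label{KL}
\sum_{k\ge1}g_k(u)g_k(u')=\sigma^2(u\wedge u'-uu'),\qquad\text{uniformly on }[0,1]^2 .
\end{equation}
With independent white noises $W^k$, consider
\begin{equation}\label{approx}
\partial_tu^{(n)}=\tfrac12\partial_x^2u^{(n)}+f(u^{(n)})+\sum_{k\le n}g_k(u^{(n)})\,\dot W^k .
\end{equation}
The coefficients are Lipschitz and vanish at $0$ and $1$. So \eqref{approx} has a pathwise unique strong solution with values in $[0,1]$, which is monotone in the initial profile and in $f$. These are the standard existence and comparison theorems for Lipschitz coefficients (see \cite{Shi94}), whose proofs are the same for finitely many noises as for one.

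Since $\sum_kg_k^2\le\sigma^2/4$, the moment estimate in Step 1 above, with $q$ replaced by $1$, holds uniformly in $n$. The laws of $u^{(n)}$ are therefore tight in $C((0,\infty)\times\R)$.

Solve \eqref{approx} with the same noises for finitely many initial profiles and reaction terms. By \eqref{KL} and bounded convergence, every joint subsequential limit is a family of solutions of \eqref{spde} for a common filtration. The limit preserves order, and the martingales of two components $u,u'$ have cross bracket
\[
\sigma^2\int_0^t\langle u_s\wedge u_s'-u_su_s',\phi^2\rangle ds .
\]
This gives the existence of solutions and proves Lemma~\ref{mono}.

\begin{proof}[Proof of Lemma~\ref{sand}]
Fix a subsequence along which the pair of solutions of \eqref{approx} from $H_{-K}$ and $H_0$ converges in law, and call the limit $\Pi$. Given an intermediate $u_0$, add the solution of \eqref{approx} from $u_0$ and pass to a further subsequence. The outer pair still has limit law $\Pi$, and the middle component has limit law $\PP_{u_0}$ by uniqueness. This proves (2).

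For (1), the bracket density of $z=u^+-u^-$ is
\[
\sigma^2\big[u^+(1-u^+)+u^-(1-u^-)-2u^-(1-u^+)\big]=\sigma^2z(1-z).
\]
Its drift is $f(u^+)-f(u^-)$. In absolute value this is at most $\mathrm{Lip}(f)\,z$. Since $f(0)=f(1)=0$, it is also at most $\mathrm{Lip}(f)(1-u^++u^-)=\mathrm{Lip}(f)(1-z)$. It is therefore at most $\kappa z(1-z)$, as required.
\end{proof}

\section{Open questions}\label{s:open}

Our argument leaves several cases untouched.
\begin{itemize}
\item If $V_-<0<V_+$, the interface spreads linearly. Do its two ends satisfy central limit theorems? What happens when one of the speeds is zero and $f\not\equiv0$?
\item For bistable $f$, we have checked \eqref{H} only when $c_f>0$ and the noise is strong. For which other pairs $(f,\sigma)$ does it hold?
\item The speed exists under the weaker bound $|f(u)|\le C\sqrt{u(1-u)}$ \cite{MMR21}. Do Theorems~\ref{clt} and~\ref{wave} extend to that class?
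\end{itemize}

\end{document}
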